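\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\O{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\mm{\mathfrak{m}}
\def\g{\gamma}
\def\ep{\varepsilon}
\def\ov{\overline}
\def\hO{\widehat{\mathcal O}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\adj}{adj}

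\begin{document}

\title{Barth--Larsen theorems for arcs and rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that log discrepancies control the local topology of arc spaces.
If the discrepancies of a variety are large compared with the codimension
of their centers, then the small deformations of an arc that avoid the
singular locus, when there are any, form a highly connected space.
By the same method we prove that, on a Fano manifold of dimension $n$ and
index $r\ge (n+3)/2$, the space of parametrized rational curves of any
degree based at a general point is $(2r-n-3)$-connected.
Both bounds are sharp. In particular the family of minimal rational curves
through a general point satisfies the Barth--Larsen theorem, whether or not
its tangent map is an embedding.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal $\Q$-Gorenstein complex variety of dimension $n$, with
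arc space $X_\infty$. A divisorial valuation $v=q\val_E$, where $E$ is a
prime divisor on a resolution $Y\to X$, has \emph{log discrepancy}
$$
A_X(v)=q\,\big(\ord_E(K_{Y/X})+1\big).
$$
It also determines an irreducible closed set $W(v)\subset X_\infty$, its
\emph{maximal divisorial set}. Ein, Lazarsfeld and Musta\c{t}\u{a} \cite{ELM}
proved that $W(v)$ has codimension $A_X(v)$ when $X$ is smooth, and
de Fernex, Ein and Ishii \cite{dFEI} extended the formula to singular
varieties by means of Mather discrepancies.

These results measure the size of $W(v)$. One would also like to know what
$X_\infty$ looks like along it. Call an arc $\g\colon\Spec\C[[t]]\to X$
\emph{nondegenerate} if it is not contained in $\Sing X$. By a theorem of
Grinberg, Kazhdan and Drinfeld \cite{GK,Dr}, the formal neighborhood of such
an arc in $X_\infty$ is the product of an infinite dimensional formal disc
and the completion of a scheme of finite type $N$ at a point $o$. We call
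$(N,o)$ a \emph{model} of $\g$. Embedding dimensions and codimensions in arc
spaces are by now well understood \cite{MR,dFD,CdFD}, and models have been
described for toric varieties \cite{BS}. Much less is known about their
topology. Already for the threefold node a model can have two branches.

Our first goal is to show that discrepancies govern this topology. We use
Drinfeld's construction of $N$, which is recalled in
Section~\ref{sec:models}. There is a smooth open subset $N^\circ\subset N$
parametrizing the deformations of $\g$ that miss $\Sing X$ altogether. Let
$P(\g)$ be its intersection with a small ball around $o$. The construction
involves a choice of equations for $X$, and the following holds for every
choice.

\begin{thm}\label{thm:arcs}
Let $c\ge2$ be an integer. Assume that $\Sing X$ has codimension at least
$c+2$, and that
\begin{equation}\label{eq:hyp}
2A_X(v)\ \ge\ \codim(Z,X)+c
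\end{equation}
for every divisorial valuation $v$ whose center $Z$ is contained in
$\Sing X$. Then, for every nondegenerate arc $\g$, the space $P(\g)$ is
either empty or $(c-2)$-connected.
\end{thm}

For an isolated Gorenstein singularity with minimal log discrepancy $a$,
where $n/2+1\le a\le n-1$, the connectivity is $2a-n-2$. Shokurov's
conjecture predicts that $a\le n-1$ at every singular point, and it would
make the first hypothesis a consequence of the second; see \cite{Lan} for
the boundedness of $a$. No assumption is made on the equations of $X$ or on
its embedding dimension. The bound is attained by ordinary double points
(Example~\ref{eg:node}). We do not decide in general whether $P(\g)$ can be
empty under these hypotheses. For cones over Fano manifolds we show that it
cannot, and that all models are analytically irreducible
(Corollary~\ref{cor:cone}).

On a cone, an arc is moved off the vertex by means of rational curves on the
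base. This suggests a global counterpart of Theorem~\ref{thm:arcs}. Let $V$
be a Fano manifold, and write $-K_V=rL$ with $L$ an ample line bundle. For
$z\in V$ and $k\ge0$ let
$$
\Rat_k(V,z)=\{f\colon\P^1\to V\mid f(\infty)=z,\ \deg f^*L=k\}.
$$
For general $z$ this space is smooth of pure dimension $kr$.

\begin{thm}\label{thm:fano}
Let $V$ be a Fano manifold of dimension $n$ with $-K_V=rL$ and $2r\ge n+3$.
Then, for every $k\ge1$ and for general $z\in V$, the space $\Rat_k(V,z)$
is nonempty and $(2r-n-3)$-connected.
\end{thm}

Starting with the work of Segal \cite{Seg}, the topology of such spaces has
been studied for special targets, such as flag manifolds \cite{BHMM} and
affine hypersurfaces of very small degree \cite{BrS}, with emphasis on large
$k$. Their irreducibility for hypersurfaces is the subject of
\cite{HRS,BV,BR}. Theorem~\ref{thm:fano} holds in every degree, and its
proof uses neither a group action nor a projective embedding of small degree.
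The inequality $2r\ge n+3$ is the one under which Wi\'sniewski \cite{Wi}
proved that $V$ has Picard number one.

The case $k=1$ has a classical form. The quotient $\cK_z$ of $\Rat_1(V,z)$
by the reparametrizations fixing $\infty$ is the family of minimal rational
curves through $z$. It is a smooth projective variety of dimension $r-2$,
and it carries the tangent morphism $\tau_z\colon\cK_z\to\P^{n-1}$ to the
space of tangent directions at $z$ \cite{Ke}.

\begin{cor}\label{cor:vmrt}
Under the assumptions of Theorem~\ref{thm:fano}, the map
$$
(\tau_z)_*\colon\pi_j(\cK_z)\longrightarrow\pi_j(\P^{n-1})
$$
is bijective for $j\le 2\dim\cK_z-(n-1)$, and surjective in the next degree.
\end{cor}

If $L$ is very ample, then $\tau_z$ is an embedding and this is the theorem
of Barth and Larsen \cite{BL,Lar}. For an abstract Fano manifold that
theorem does not apply. The case $j=0$ concerns a question of Hwang
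\cite{Hw}, and was treated under additional hypotheses by Kebekus and
Kov\'acs \cite{KK}.

Both theorems are proved by letting the source degenerate along the family
$xy=\ep$. We place a copy of the arc on each branch of the node $xy=0$. The
maps that send the node to a singular point have codimension at least $c$ in
the special fiber: each branch costs a log discrepancy, and the matching
condition at the node is saved. By a Lefschetz theorem, the special fiber
and the total space then have the same homotopy in low degrees. But in the
total space a deformation of the arc can be carried from one branch to the
other, and this forces its homotopy class to be trivial. The last step is
in the spirit of the Eckmann--Hilton argument. It uses a factorization
property familiar from the theory of quasi-maps \cite{FM}; for quasi-maps
on nodal curves see \cite{CKM}.

\section{Homotopy of a special fiber}\label{sec:lefschetz}

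This preliminary section contains the topological input. Schemes of finite
type over $\C$ are given the classical topology.

Let $M\subset\C^s$ be a locally closed algebraic set, and let $o\in\C^s$.
By the local conic structure of algebraic sets, the homotopy type of
$M\cap B$ is the same for all small closed balls $B$ centered at $o$, and
the inclusions between these sets are homotopy equivalences. If $o\notin M$,
then $M\cap B$ retracts by deformation onto $M\cap\partial B$, compatibly
with any given algebraic subset. For an affine subspace $\Lambda$ we write
$\Lambda_\delta$ for its $\delta$-neighborhood.

\begin{thm}[{\cite[Part II, \S1.3]{GM}; see also \cite{HL}}]\label{thm:GM}
Suppose that $M$ is smooth of pure dimension $m$, and let $\Lambda$ be an
affine subspace of codimension $b$ through $o$. If $B$ is small enough, and
then $\delta>0$ is small enough, the pair
$(M\cap\partial B,\ M\cap\partial B\cap\Lambda_\delta)$ is
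$(m-b-1)$-connected.
\end{thm}

\begin{lem}\label{lem:fiber}
Let $\ep\colon\cN\to\A^1$ be a morphism of finite type, and let $o$ be a
point of $\cN_0=\ep^{-1}(0)$. Let $M\subset\cN$ be an open subset that is
smooth over $\A^1$ of pure relative dimension $m$, and put
$M_0=M\cap\cN_0$. Assume that
$$
\dim(\cN_0\setminus M_0)\le m-c
$$
for some $c\ge2$. Then $o$ has arbitrarily small neighborhoods $B$ in $\cN$
with the following property: for $0\le j\le c-2$, two maps
$S^j\to M_0\cap B$ that are homotopic in $M\cap B$ are homotopic in
$M_0\cap B$.
\end{lem}

\begin{proof}
This is clear if $o\in M$, so assume that $o\notin M$. We may suppose that
$\cN$ is closed in $\C^s$ and that $\ep$ is one of the coordinates. We take
for $B$ the trace of a small ball, and work on its boundary. Choose an
affine subspace $\Lambda$ of codimension $m-c$ through $o$ which meets
$\cN_0\setminus M_0$, near $o$, only in $o$, and which is not contained in
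$\{\ep=0\}$. Let $\Lambda'=\Lambda\cap\{\ep=0\}$. The compact set
$$
\Sigma=\cN\cap\partial B\cap\Lambda'=\cN_0\cap\partial B\cap\Lambda
$$
lies in $M_0$. For small $\delta$, its neighborhoods
$\cN\cap\partial B\cap\Lambda'_\delta$ and
$\cN_0\cap\partial B\cap\Lambda_\delta$ therefore lie in $M$ and $M_0$, and
they retract by deformation onto $\Sigma$.

Apply Theorem~\ref{thm:GM} to $(M,\Lambda')$ and to $(M_0,\Lambda)$. We find
that both $(M\cap\partial B,\Sigma)$ and $(M_0\cap\partial B,\Sigma)$ are
$(c-1)$-connected. By the second fact the two given maps can be deformed
into $\Sigma$ within $M_0\cap\partial B$. By the first, since $j+1\le c-1$,
a homotopy between the resulting maps can be deformed into $\Sigma$ with its
ends fixed.
\end{proof}

\section{Finite dimensional models of arcs}\label{sec:models}

In this section we recall the construction of \cite{Dr}, in a form that
allows the source to acquire a node.

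Let $\g$ be a nondegenerate arc on $X$. We replace $X$ by an affine
neighborhood of $\g(0)$ and embed it in $\A^n\times\A^l$, with coordinates
$(u,w)$. The generic point of $\g$ is a smooth point of $X$. So, after
reordering the coordinates, we can find equations $F=(F_1,\dots,F_l)$ in the
ideal of $X$ and a polynomial $g$ such that, setting
$$
J=\partial F/\partial w,\qquad J^*=g\cdot\adj(J),\qquad h=g\cdot\det J,
$$
the schemes $X$ and $\{F=0\}$ agree where $h\ne0$, and $h(\g)\neq0$. We fix
such a choice. Note that $JJ^*=J^*J=h\cdot\mathrm{Id}$, and that
$u\colon X\to\A^n$ is \'etale where $h\ne0$. In particular $h$ vanishes on
$\Sing X$.

Let $\cC\to T$ be either the line $\A^1$ over a point, or the family
$$
\A^2\longrightarrow\A^1,\qquad (x,y)\mapsto\ep=xy,
$$
whose fibers we denote by $C_\ep$.

\begin{defi}
For $d\ge0$, let $N_d(\cC)$ be the scheme over $T$ whose points with values
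in a $\C$-algebra $A$ consist of a point of $T(A)$, a relative effective
Cartier divisor $D\subset\cC_A$ which is finite of degree $d$ over $A$, and
elements
$$
\bar u\in(\O/I^3)^n,\qquad \bar w\in(\O/I^2)^l,
$$
where $I\subset\O=\O_{\cC_A}$ is the ideal of $D$, such that
\begin{equation}\label{eq:model}
h(\bar u,\bar w)\ \text{ generates } I/I^2
\qquad\text{and}\qquad
(J^*F)(\bar u,\bar w)\equiv0 \mod I^3 .
\end{equation}
Let $N_d(\cC)^\circ$ be the open subset where $(\bar u,\bar w)$ maps the
support of $D$ into the complement of $\Sing X$.
\end{defi}

The second condition in \eqref{eq:model} is tested on lifts $u,w$ with
entries in the $I$-adic completion $\hO$. It does not depend on the lifts.
Indeed $q=h(u,w)$ generates $I\hO$ and is not a zero divisor. If the
condition holds for $(u,w)$, then multiplying by $J$ gives
$F(u,w)\equiv0$ modulo $q^2$. We have
\begin{equation}\label{eq:taylor}
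F(u,w+q^2\delta)=F(u,w)+q^2J\delta+q^4Q(\delta)
\end{equation}
with $Q$ polynomial, and $J^*$ changes by a multiple of $q^2$. Hence the
condition holds for $(u,w+q^2\delta)$. It follows that $N_d(\cC)$ is a
locally closed subscheme of a vector bundle over an open subset of the
relative Hilbert scheme of $\cC$.

A \emph{solution} over a point $(D,\bar u,\bar w)$ is a lift
$(u,w)\in\hO^{n+l}$ with $F(u,w)=0$. Since $h(u,w)$ is not a zero divisor,
a solution is a morphism $\Spec\hO\to X$. It determines the point over which
it lies, because $D$ is cut out by $h(u,w)$. Conversely, a morphism
$\Spec\hO\to X$ along which $h$ generates $I\hO$ is a solution over a point
of $N_d(\cC)$.

\begin{lem}[\cite{Dr}]\label{lem:newton}
Let $(D,\bar u,\bar w)$ be an $A$-point of $N_d(\cC)$. For every lift
$u\in\hO^n$ of $\bar u$ there is a unique lift $w$ of $\bar w$ such that
$(u,w)$ is a solution.
\end{lem}

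\begin{proof}
Start from any lift $w$. Multiplying \eqref{eq:taylor} by the injective
matrix $J^*$ and dividing by $q^3$, we see that $F(u,w+q^2\delta)=0$ is
equivalent to
$$
\delta=-q^{-3}J^*F(u,w)-qJ^*Q(\delta).
$$
The right hand side is a contraction for the $I$-adic topology.
\end{proof}

\begin{defi}
Let $d=\ord_t h(\g)$. The \emph{model} of $\g$ is $N=N_d(\A^1)$, with the
point $o$ over which $\g$ is a solution. We put $N^\circ=N_d(\A^1)^\circ$
and $P(\g)=N^\circ\cap B$, where $B$ is a small ball around $o$.
\end{defi}

A deformation of $\g$ over a local Artinian ring is a solution over a
deformation of $o$. By Lemma~\ref{lem:newton} and Weierstrass division, the
formal neighborhood of $\g$ is thus the product of that of $o$ with an
infinite dimensional formal disc. This is the decomposition quoted in the
introduction.

\begin{eg}\label{eg:node}
Let $X$ be the ordinary double point $u_1w=u_2^2+\dots+u_n^2$, with $n\ge3$.
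Take $h=u_1$, and let $\g$ be given by $u_1=t$, the other coordinates being
zero. Here $d=1$, so $D$ is a point. The equations \eqref{eq:model}
determine $\bar w$, and their only other effect is to require that $u_1$
vanishes simply at $D$ and that $u_2^2+\dots+u_n^2$ vanishes at $D$. So $N$
is the product of a smooth variety and the quadric cone in $\C^{n-1}$, and
$N^\circ$ is obtained by removing the vertex. Therefore $P(\g)$ is homotopy
equivalent to the Stiefel manifold of $2$-frames in $\R^{n-1}$, which is not
$(n-3)$-connected. The minimal log discrepancy is $n-1$, so for $n\ge4$
Theorem~\ref{thm:arcs} applies with $c=n-2$ and is sharp. For $n=3$ the
space $P(\g)$ is disconnected.
\end{eg}

\section{Codimension of the locus meeting the singularities}

In this section we estimate dimensions in $N_d(\cC)$. Let $R=K_{X/\A^n}$ be
the ramification divisor of $u$. It is effective, $\Q$-Cartier, and supported
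on $\{h=0\}$. For a solution with values in a field, let $\rho$ be the sum
of the orders of $R$ along the formal branches of the curve at the points of
$D$.

\begin{lem}\label{lem:rho}
The number $\rho$ depends only on the connected component of $N_d(\cC)$ over
which the solution lies.
\end{lem}

\begin{proof}
Choose $e,e'>0$ such that $eR$ and $e'\operatorname{div}(h)-eR$ are
effective Cartier divisors. Along a solution with values in a ring $A$, they
pull back to finitely presented closed subschemes of $e'D$. The lengths of
their fibers over $\Spec A$ are $e\rho$ and $e'd-e\rho$. Both are upper
semicontinuous, so $\rho$ is locally constant on $\Spec A$. By
Lemma~\ref{lem:newton}, solutions exist over every affine open subset of
$N_d(\cC)$, and two solutions over the same point are joined by a line of
solutions.
\end{proof}

\begin{prop}\label{prop:smooth}
The scheme $N_d(\cC)^\circ$ is smooth over $T$, of relative dimension
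$3nd-\rho$.
\end{prop}

\begin{proof}
Let $A'\to A$ be a surjection of local Artinian $\C$-algebras with residue
field $\C$. Take an $A$-point of $N_d(\cC)^\circ$, a solution over it, and a
lift to $A'$ of its image in $T$. The solution maps $\Spec\hO$ into
$X_{\reg}$, so it extends to the corresponding completion of $\cC_{A'}$.
The pull-back of $h$ is not a zero divisor on the closed fiber. Hence it
defines a relative Cartier divisor that extends $D$, and we obtain an
$A'$-point. This proves smoothness.

Now let $\varphi$ be a solution over a complex point. Its first order
deformations on the fixed curve form the free $\hO$-module
$\Theta=\varphi^*T_X$. By Lemma~\ref{lem:newton}, $\Theta$ surjects onto the
relative tangent space, and $du$ maps the kernel of this surjection
isomorphically onto $I^3\hO^n$. The map $du\colon\Theta\to\hO^n$ is
injective. The length of its cokernel is the colength of its determinant,
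which is $\rho$. So the tangent space has dimension $3nd-\rho$.
\end{proof}

We shall use the following facts from \cite{ELM} and
\cite[Theorem~0.1 and Sections~2--3]{dFEI}. If an irreducible cylinder in
the arc space of $\A^n$ does not dominate $\A^n$, then its generic point
defines a divisorial valuation $v'$. The cylinder is contained in $W(v')$,
and therefore has codimension at least $A_{\A^n}(v')$.

\begin{prop}\label{prop:local}
Let $p\in C_0$ and $d\ge1$. Let $Y$ be an irreducible locally closed subset
of the fiber of $N_d(\A^2)$ over $\ep=0$, along which $D$ is supported at
$p$. Let $Z\subset X$ be the closure of the set of images of $p$.
\begin{enumerate}
\item[(i)] If $p$ is a smooth point of $C_0$, there is a divisorial
valuation $v$ with center $Z$ such that
$$\dim Y\le 3nd-\rho-A_X(v).$$
\item[(ii)] If $p$ is the node, there are divisorial valuations $v_1,v_2$
with center $Z$ such that
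$$\dim Y\le 3nd-\rho-\big(A_X(v_1)+A_X(v_2)-\codim(Z,X)\big).$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $(\hO,\mm)$ be the complete local ring of $C_0$ at $p$, and put $k=3d$,
so that $\mm^k\subset I^3$. Let $Y'$ be the affine bundle over $Y$ of lifts
of $\bar u$ to $(\hO/\mm^k)^n$. Then
\begin{equation}\label{eq:Yprime}
\dim Y'=\dim Y+n\big(\dim_\C\hO/\mm^k-3d\big).
\end{equation}
For each branch $i$ of $C_0$ at $p$, let
$\Gamma_i\subset Z\times(\C[t]/t^k)^n$ be the image of $Y'$ under the map
that records the image of $p$ and the restriction of $u$ to the branch.

Since $u$ is \'etale where $h\ne0$, an arc of $\A^n$ has only finitely many
lifts to $X$ along which $h$ is not identically zero. Given the jets of $u$,
fix power series that extend them. Lemma~\ref{lem:newton} then shows that
the maps
$$
Y'\to\prod_i\Gamma_i\qquad\text{and}\qquad\Gamma_i\to(\C[t]/t^k)^n
$$
have finite fibers.

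Consider the solution over the generic point of $Y'$ in which all remaining
coefficients of $u$ are indeterminates. On branch $i$ it is an arc of $X$,
whose image in $\A^n$ is the generic point of a cylinder of codimension
$nk-\dim\Gamma_i$. So this arc dominates $X$, and it defines a valuation
$v_i$ with center $Z$. As $v_i(h)>0$ and $\C(X)$ is finite over $\C(u)$, the
restriction $v_i'$ of $v_i$ to $\C(u)$ is nontrivial. Hence $v_i'$ is
divisorial, and so is $v_i$. By the ramification formula (see the proof of
\cite[Proposition~5.20]{KM}),
$$
nk-\dim\Gamma_i\ \ge\ A_{\A^n}(v'_i)=A_X(v_i)+v_i(R).
$$
Moreover $\sum_iv_i(R)=\rho$. In case (i) we have $Y'=Y$, and the assertion
follows.

In case (ii) the image of $Y'$ lies in $\Gamma_1\times_Z\Gamma_2$ and
dominates $Z$. Therefore
$$
\dim Y'\le\dim\Gamma_1+\dim\Gamma_2-\dim Z
\le 2nk-\rho-A_X(v_1)-A_X(v_2)-\dim Z .
$$
We conclude by \eqref{eq:Yprime}, since $\dim_\C\hO/\mm^k=2k-1$.
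\end{proof}

\begin{cor}\label{cor:codim}
Assume the hypotheses of Theorem~\ref{thm:arcs}. Let $\cN$ be a connected
component of $N_d(\A^2)$, let $\cN^\circ=\cN\cap N_d(\A^2)^\circ$, and let
$m=3nd-\rho$. Then $\dim(\cN_0\setminus\cN^\circ)\le m-c$.
\end{cor}

\begin{proof}
Let $Y$ be an irreducible component of $\cN_0\setminus\cN^\circ$. Suppose
that, at a general point of $Y$, the support of $D$ contains $s$ smooth
points of $C_0$. Fixing the support and the local degrees $d_p$ of $D$, we
obtain an irreducible subset of dimension at least $\dim Y-s$. A point of
this subset is a collection of points of the schemes $N_{d_p}(\A^2)$, one
for each $p$ in the support. We apply Proposition~\ref{prop:local} to a
dense open subset of the image in each factor. Since $d$ and $\rho$ are sums
of local terms, we get
$$
\dim Y\le m-\sum_p\kappa_p,
$$
where $\kappa_p=A_X(v)-1$ at a smooth point, and
$\kappa_p=A_X(v_1)+A_X(v_2)-\codim(Z,X)$ at the node.

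If $Z\not\subset\Sing X$, then every divisorial valuation with center $Z$
has log discrepancy at least $\codim(Z,X)\ge1$, so $\kappa_p\ge0$. If
$Z\subset\Sing X$, then \eqref{eq:hyp} gives $\kappa_p\ge c$ at the node.
It also gives $A_X(v)\ge c+1$, because $\codim(Z,X)\ge c+2$, so
$\kappa_p\ge c$ at a smooth point as well. As $Y$ is disjoint from
$\cN^\circ$, we have $Z\subset\Sing X$ for at least one $p$.
\end{proof}

\section{Connectivity of the models}\label{sec:swap}

We first describe the motion that exchanges the two branches of the node.
Fix $a\in\C\setminus\{0\}$. The function
$$
t=x+y-a\colon\ C_\ep\longrightarrow\A^1
$$
is finite and flat of degree two, and it is \'etale over $t=0$ when
$4\ep\ne a^2$. For $\theta\in[0,1]$ put
\begin{equation}\label{eq:path}
x_\pm=\frac a2\big(1\pm e^{i\pi\theta}\big),\qquad
\ep(\theta)=x_+x_-,\qquad
p_\pm(\theta)=(x_\pm,x_\mp).
\end{equation}
Then $p_+(\theta)$ and $p_-(\theta)$ are the two distinct zeros of $t$ on
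$C_{\ep(\theta)}$. We have $\ep(0)=\ep(1)=0$. The zero on the $x$-axis is
$p_+$ for $\theta=0$, and it is $p_-$ for $\theta=1$.

\begin{proof}[Proof of Theorem~\ref{thm:arcs}]
Let $(N,o)$ be the model of $\g$, with $N=N_d(\A^1)$, and assume that
$P(\g)=N^\circ\cap B$ is nonempty. Pulling back $o$ by the map $x+y-a$, for
all $a$ and $\ep$, defines a morphism
$$
\sigma\colon\A^2\to N_{2d}(\A^2),\qquad(a,\ep)\mapsto\sigma(a,\ep).
$$
Let $\cN$ be the connected component containing $o'=\sigma(0,0)$. By
Proposition~\ref{prop:smooth} and Corollary~\ref{cor:codim},
Lemma~\ref{lem:fiber} applies to $M=\cN^\circ$ at $o'$.

A relative Cartier divisor on $C_0$ restricts to a relative Cartier divisor
on the $x$-axis. So restriction to this axis defines a morphism $\pi$ from a
neighborhood of $o'$ in $\cN_0$ to $N$. It sends $o'$ to $o$, and points of
$M_0$ to $N^\circ$. Choose a neighborhood $B'$ of $o'$ as in
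Lemma~\ref{lem:fiber}, so small that $\pi(\cN_0\cap B')\subset B$.

Translations of $\A^1$ act on $N$ and preserve $N^\circ$; denote by
$\mathrm{tr}_a$ the one that moves $0$ to $a$. Fix $a\ne0$ so small that the
path $\sigma(a,\ep(\theta))$ lies in the interior of $B'$, and the path
$\mathrm{tr}_{\theta a}(o)$ lies in the interior of $B$.

There is a disc around $t=0$ over which all the double covers
$C_{\ep(\theta)}\to\A^1$ split into two sheets, one through $p_+(\theta)$
and one through $p_-(\theta)$. If $\alpha,\beta\in N$ are close to $o$, then
their divisors are supported in this disc. Let
$G_\theta(\alpha,\beta)\in\cN$ be the point obtained by placing $\alpha$ on
the first sheet and $\beta$ on the second. It depends continuously on
$(\theta,\alpha,\beta)$, and it lies in $M$ when $\alpha,\beta\in N^\circ$.
By construction,
\begin{equation}\label{eq:G}
G_\theta(o,o)=\sigma(a,\ep(\theta)),\qquad
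\pi G_0(\alpha,\beta)=\mathrm{tr}_a(\alpha),\qquad
\pi G_1(\alpha,\beta)=\mathrm{tr}_a(\beta).
\end{equation}
Choose a ball $B''\subset B$ around $o$ such that
$G_\theta(B''\times B'')\subset B'$ and
$\mathrm{tr}_{\theta a}(B'')\subset B$ for all $\theta$. Fix a point
$\beta\in N^\circ\cap B''$.

Let $f\colon S^j\to P(\g)$ be any map, with $0\le j\le c-2$. After a
homotopy, $f$ takes values in $N^\circ\cap B''$. The maps $G_0(f,\beta)$ and
$G_1(f,\beta)$ take values in $M_0\cap B'$, and $G_\theta(f,\beta)$ is a
homotopy between them in $M\cap B'$. By Lemma~\ref{lem:fiber} they are
homotopic in $M_0\cap B'$. Applying $\pi$ and using \eqref{eq:G}, we see
that $\mathrm{tr}_a\circ f$ is homotopic in $P(\g)$ to a constant map. Since
$f$ is homotopic to $\mathrm{tr}_a\circ f$ in $P(\g)$, the theorem follows.
\end{proof}

\section{Rational curves on Fano manifolds}

Theorem~\ref{thm:fano} is not a formal consequence of
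Theorem~\ref{thm:arcs}, since complete curves have fewer deformations than
arcs. We repeat the argument with polynomial arcs on a cone.

Let $V$, $L$, $r$ and $n=\dim V$ be as in Theorem~\ref{thm:fano}, and put
$$
c=2r-n-1\ge2 .
$$
Through every point of $V$ there is a rational curve of anticanonical degree
at most $n+1<2r$ \cite[V.1.6]{Kol}. It has degree one with respect to $L$,
and its multiple covers show that $\Rat_k(V,z)\ne\emptyset$. If $r>n$, then
$(V,L)=(\P^n,\O(1))$ by the theorem of Kobayashi and Ochiai. In that case
$\Rat_k(V,z)$ is the complement of a subvariety of codimension $n$ in an
affine space, so it is $(2n-2)$-connected and the theorem holds. We assume
from now on that $r\le n$, that is,
\begin{equation}\label{eq:r}
r-1\ge c.
\end{equation}

Fix $k\ge1$. There is a dense open set $V'\subset V$ such that every
morphism $\P^1\to V$ of degree at most $2k$ whose image meets $V'$ is free
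\cite[II.3.10--3.11]{Kol}. We shall prove the theorem for all $z\in V'$.

Let $X=\Spec\bigoplus_{j\ge0}H^0(V,L^j)$ be the cone, with vertex $0$. It has
dimension $n+1$, and $X\setminus\{0\}\to V$ is a principal $\C^*$-bundle. We
write $\lambda\cdot e$ for the action of $\lambda\in\C$ on $e\in X$. Let
$U'\subset X\setminus\{0\}$ be the inverse image of $V'$, and fix $e\in U'$
over $z$.

For $e'\in U'$, let $S_k(e')$ be the set of morphisms $\g\colon\A^1\to X$
such that $t^{-k}\cdot\g(t)$ tends to $e'$ as $t\to\infty$. Those that miss
the vertex are identified with $\Rat_k(V,z')$, where $z'$ is the image of
$e'$. Since $V$ is proper, every $\g\in S_k(e')$ can be written uniquely as
\begin{equation}\label{eq:factor}
\g(t)=g(t)\cdot\g'(t),
\end{equation}
where $g$ is a monic polynomial of some degree $b\le k$, and
$\g'\in S_{k-b}(e')$ misses the vertex.

\begin{defi}
Let $\cS$ be the space of pairs $(\ep,\Gamma)$, where
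$\Gamma\colon C_\ep\to X$ is a morphism such that $x^{-k}\cdot\Gamma$ tends
to $e$ as $x\to\infty$, and $y^{-k}\cdot\Gamma$ tends to some point of $U'$
as $y\to\infty$. Let $M\subset\cS$ be the open subset where $\Gamma$ misses
the vertex.
\end{defi}

Let $\ov C_\ep\subset\P^2$ be the closure of $C_\ep$, with points at
infinity $\infty_x$ and $\infty_y$. A map $\Gamma$ as above is a homomorphism
of graded rings
$$
\textstyle\bigoplus_jH^0(V,L^j)\longrightarrow
\bigoplus_jH^0(\ov C_\ep,\O(jk))
$$
satisfying a closed condition at $\infty_x$ and an open one at $\infty_y$.
Thus $\cS$ is a scheme of finite type over $\A^1$.

\begin{lem}\label{lem:S}
The scheme $M$ is smooth over $\A^1$ of relative dimension $2kr$, and
$\dim(\cS_0\setminus M_0)\le 2kr-c$.
\end{lem}

\begin{proof}
A point of $M$ is a morphism $f\colon\ov C_\ep\to V$ with $f(\infty_x)=z$,
$f(\infty_y)\in V'$ and $f^*L\cong\O(k)$; the isomorphism is fixed by the
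choice of $e$. Every component of $\ov C_\ep$ meets $f^{-1}(V')$, so $f$ is
free on it. Hence $H^1(f^*T_V(-\infty_x))=0$, and the first assertion
follows from deformation theory and Riemann--Roch.

A point of $\cS_0$ is a pair $\g_1\in S_k(e)$, $\g_2\in S_k(e')$, with
$e'\in U'$ and $\g_1(0)=\g_2(0)$. Write $\g_i=g_i\cdot\g_i'$ as in
\eqref{eq:factor}, with $b_i=\deg g_i$. Outside $M_0$ we have $b_1+b_2\ge1$.

Suppose first that the common value at $0$ is the vertex. Then $g_i(0)=0$,
so $b_i\ge1$ for both $i$. Counting the $n+1$ parameters of $e'$, these
pairs form a set of dimension at most
$$
n+1+\sum_{i=1}^2\big((k-b_i)r+b_i-1\big)\le n+1+2(k-1)r=2kr-c .
$$
Suppose next that it is not the vertex. Once $\g_1$ and $g_2$ are given,
$\g_2'(0)$ is prescribed. So $\g_2'$ is determined by a free morphism
$\P^1\to V$ of degree $k-b_2$ with prescribed value at $0$. These pairs
therefore form a set of dimension at most
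$$
\sum_{i=1}^2\big((k-b_i)r+b_i\big)=2kr-(b_1+b_2)(r-1),
$$
which is at most $2kr-c$ by \eqref{eq:r}.
\end{proof}

Restriction to the $x$-axis gives a morphism
$\pi\colon M_0\to\Rat_k(V,z)$. We also have the morphism
$$
\sigma\colon\A^2\to\cS,\qquad\sigma(a,\ep)=\big(\ep,\ (x+y-a)^k\cdot e\big).
$$
The next lemma replaces the maps $G_\theta$ of Section~\ref{sec:swap}.

\begin{lem}\label{lem:glue}
Fix $a\ne0$, and let $\ep(\theta)$ be as in \eqref{eq:path}. Let
$\Omega\subset\cS$ be a neighborhood of the path $\sigma(a,\ep(\theta))$.
For any two maps $\alpha,\beta\colon S^j\to\Rat_k(V,z)$ there is a homotopy
$G_\theta\colon S^j\to M\cap\Omega$, lying over $\ep(\theta)$, such that
$\pi G_0$ is homotopic to $\alpha$ and $\pi G_1$ is homotopic to $\beta$.
\end{lem}

\begin{proof}
Let $T=\A^1\setminus\{a^2/4\}$ and $t=x+y-a$. Take the product of the family
$(\ov C_\ep)_{\ep\in T}$ with a line with coordinate $s$, and blow up the
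subscheme $t=s=0$ of its affine part. We get a flat family
$\cC'\to T\times\A^1$ of nodal curves of genus zero, with exceptional divisor
$E$. For $s\ne0$ the fiber is $\ov C_\ep$. For $s=0$ it is $\ov C_\ep$ with a
line attached at each of the two zeros of $t$. These lines have coordinate
$t'=t/s$, and are attached at $t'=\infty$.

Let $\cH\to T\times\A^1$ be the scheme of morphisms from the fibers of
$\cC'$ to $V$ that send $\infty_x$ to $z$. For $\zeta\in S^j$ and
$\theta\in[0,1]$, let $f_{\zeta,\theta}$ be the point of $\cH$ over
$(\ep(\theta),0)$ which is constant on the conic, equal to $\alpha(\zeta)$
on the line at $p_+(\theta)$, and equal to $\beta(\zeta)$ on the line at
$p_-(\theta)$. The bundle $f_{\zeta,\theta}^*T_V$ is globally generated on
every component, so $H^1(f_{\zeta,\theta}^*T_V(-\infty_x))=0$. Thus $\cH$ is
smooth over $T\times\A^1$ along this compact family, and we replace $\cH$ by
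a neighborhood of the family. Integrating a $C^\infty$ lift of the vector
field $\partial/\partial(\operatorname{Re}s)$, we extend the family to a
continuous family $f_{\zeta,\theta,s}$ over $(\ep(\theta),s)$, for small
real $s\ge0$.

The line bundle $\O(k)(-kE)$ has the same degree as the pull-back of $L$ on
every component of every fiber over $\cH$. So there is a unique isomorphism
between them that is normalized by $e$ at $\infty_x$. Composing with the
inclusion in $\O(k)$ and pushing forward to the conics, we obtain a morphism
$\cH\to\cS$. For $s\ne0$ it sends a map $\ov C_\ep\to V$ to the
corresponding point of $M$, and it sends $f_{\zeta,\theta}$ to
$\sigma(a,\ep(\theta))$. Hence, for a fixed small $s>0$, the maps
$G_\theta(\zeta)=f_{\zeta,\theta,s}$ take values in $M\cap\Omega$.

It remains to identify $\pi G_0$ and $\pi G_1$. For $\ep=0$, the part of
$\cC'$ over the closure of the $x$-axis is the blowup of $\P^1\times\A^1$ at
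$(a,0)$. The function $t'=(x-a)/s$ defines a second blowdown to
$\P^1\times\A^1$, which contracts the strict transform of $\{s=0\}$. Our
morphisms are constant on that curve, so they factor through this blowdown.
Therefore the based maps
$$
t'\longmapsto(\pi f_{\zeta,0,s})(a+st')
$$
form a continuous family that extends to $s=0$, with value $\alpha(\zeta)$.
The group of affine reparametrizations is connected, so $\pi G_0$ is
homotopic to $\alpha$. For $\theta=1$ the line attached to the $x$-axis
carries $\beta(\zeta)$, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
By Lemma~\ref{lem:S}, we may apply Lemma~\ref{lem:fiber} to $\cS$ at
$\sigma(0,0)$. Let $\Omega$ be a neighborhood provided by that lemma, and
choose $a\ne0$ so small that the path $\sigma(a,\ep(\theta))$ lies in its
interior. Let $\alpha\colon S^j\to\Rat_k(V,z)$ be any map, with
$0\le j\le c-2=2r-n-3$, and let $\beta$ be a constant map. The maps $G_0$ and
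$G_1$ of Lemma~\ref{lem:glue} are homotopic in $M\cap\Omega$, hence in
$M_0$. Applying $\pi$, we conclude that $\alpha$ is homotopic to $\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vmrt}]
For general $z$, every $f\in\Rat_1(V,z)$ is an immersion at $\infty$
\cite[Theorem~3.3]{Ke}. Let $\widetilde\cK$ be the quotient of $\Rat_1(V,z)$
by translations. It is homotopy equivalent to $\Rat_1(V,z)$, and it is a
principal $\C^*$-bundle over $\cK_z$. The derivative at $\infty$ identifies
this bundle with the pull-back by $\tau_z$ of
$T_zV\setminus\{0\}\to\P^{n-1}$. So $\tau_z$ has the same homotopy fiber as
$\widetilde\cK\to T_zV\setminus\{0\}$. The source of the latter map is
$(2r-n-3)$-connected by Theorem~\ref{thm:fano}, and the target is
$(2n-2)$-connected. The assertion follows, since
$2r-n-3=2\dim\cK_z-(n-1)$.
\end{proof}

\begin{eg}
Theorem~\ref{thm:fano} is sharp in each of the following cases.
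$$
\begin{array}{lcclc}
V & n & r & \cK_z & 2r-n-3\\ \hline
\text{quadric } Q^n & n & n & Q^{n-2} & n-3\\
\mathrm{Gr}(2,m),\ m\ge4 & 2m-4 & m & \P^1\times\P^{m-3} & 1\\
\text{spinor tenfold} & 10 & 8 & \mathrm{Gr}(2,5) & 3\\
\text{Cayley plane} & 16 & 12 & \text{spinor tenfold} & 5
\end{array}
$$
In the first row $\Rat_1(V,z)$ is homotopy equivalent to the Stiefel manifold
of $2$-frames in $\R^n$. In the other rows the Betti number of $\cK_z$ in
degree $2r-n-2$ is two. The hypothesis $2r\ge n+3$ cannot be weakened either:
for $V=\P^m\times\P^m$ we have $2r=n+2$, and $\Rat_k(V,z)$ has $k+1$
connected components.
\end{eg}

Finally we return to arcs, and show that on these cones the empty case of
Theorem~\ref{thm:arcs} does not occur.

\begin{cor}\label{cor:cone}
Let $X$ be the cone over $(V,L)$, with $(n+3)/2\le r\le n$. For every
nondegenerate arc $\g$ on $X$, the space $P(\g)$ is nonempty and
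$(2r-n-3)$-connected, and the model $N$ has only one analytic branch at $o$.
\end{cor}

\begin{proof}
The cone is normal with Cartier canonical class. It is resolved by the total
space of $L^{-1}$, whose zero section has log discrepancy $r$. So
$A_X(v)\ge r$ for every $v$ centered at the vertex, and
Theorem~\ref{thm:arcs} applies with $c=2r-n-1$. As $N^\circ$ is smooth, it
is enough to show that it is dense in $N$.

Take a point of $N$ with values in an algebraically closed field $K$, and a
solution over it. A deformation of the solution over $K[[s]]$ defines a
$K[[s]]$-point of $N$, hence a generization of the given point together with
a solution over it. At each point of $D$ the solution is an arc of the form
$t^b\cdot\g'(t)$, with $\g'$ an arc in $X\setminus\{0\}$. Deforming the arcs
$\g'$, and passing to the geometric generic fiber, we may assume that
$\g'(0)\in U'$ whenever $b>0$.

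For such a point of $D$, let $\Sigma$ be the blowup of $\Spec K[[s,t]]$ at
the closed point, with exceptional curve $E$. The fiber $\Sigma_0=\{s=0\}$ is
the union of a disc and $E$. Map the disc to $V$ by the projection of $\g'$,
and map $E$ by a cover of degree $b$ of a free curve of degree one through
the image of $\g'(0)$. The pull-back of $T_V$ to $\Sigma_0$ has no $H^1$. So
this map extends to all infinitesimal neighborhoods of $\Sigma_0$, and then
to a morphism $f\colon\Sigma\to V$ by Grothendieck's existence theorem. We
have $f^*L\cong\O(-bE)\subset\O_\Sigma$, which defines a morphism
$\Spec K[[s,t]]\to X$ sending only the closed point to the vertex. After
scaling by a unit, it restricts to $t^b\cdot\g'(t)$ for $s=0$. Doing this at
every point of $D$ with $b>0$, and keeping the other arcs fixed, we obtain a
generization that lies in $N^\circ$.
\end{proof}

\end{document}
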